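\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\lceil F\rceil}
\DeclareMathOperator{\dv}{div}

\title{A Lazy Cut Hierarchy Algorithm for Exact Max Flow\\ in Deterministic $m\cdot 2^{O((\log\log m)^2)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm for exact $s$-$t$ maximum flow in directed graphs with running time $m\cdot 2^{O((\log\log m)^2)}\log U$. It also solves minimum-cost flow with polynomially bounded integer data in time $m\cdot 2^{O((\log\log m)^2)}$. The best earlier deterministic bound had overhead $2^{O(\log^{5/6}m\log\log m)}$, and the recent near-linear time algorithm of Wice is randomized. We use an interior point method with $O(\log m)$ long steps. Each step is computed by a first-order method in which every coordinate runs at its own rate, and in which flow conservation is enforced only on a small family of cuts. This family is not computed in advance. We route the conservation error as it appears and add a cut only when the routing gets stuck, so we never have to certify that a graph is an expander.
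\end{abstract}

\section{Introduction}

In the maximum flow problem we are given a directed graph with $n$ vertices, $m$ arcs and integer capacities at most $U$, and we look for the largest flow from $s$ to $t$ that respects the capacities. Together with its generalization to minimum-cost flow, it is a subroutine in many graph algorithms, bipartite matching being the best known. A deterministic algorithm for any of these applications needs a deterministic flow solver.

For a long time the best bound was the $\tO(m\min\{m^{1/2},n^{2/3}\}\log U)$ of Goldberg and Rao \cite{GR98}. Continuous methods changed this. Daitch and Spielman \cite{DS08} combined interior point methods (IPMs) with Laplacian solvers, and M\k{a}dry \cite{Mad13,Mad16} reweighted the barrier to go below $\sqrt m$ iterations. This approach led to the $m^{4/3+o(1)}U^{1/3}$ time algorithms of Kathuria \cite{Kat20} and of Liu and Sidford \cite{LS20}.

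Chen et al.\ \cite{CKL22} then reached almost-linear time, using an IPM with $m^{1+o(1)}$ cheap steps that are found by a dynamic data structure. Their algorithm was derandomized in \cite{BCK23}, and simpler versions appear in \cite{KMPS26,LW26}. To our knowledge, the fastest deterministic algorithm is that of van den Brand et al.\ \cite[Theorem 6.17]{BCK24}. On polynomially bounded data it takes time $m\cdot 2^{O(\log^{5/6}m\log\log m)}$.

A separate line of work concerns approximate flows in undirected graphs \cite{She13,KLOS14}. It rests on \emph{congestion approximators}: small families of cuts such that every demand which overloads none of them can be routed with low congestion. These can be built in randomized near-linear time \cite{RST14,Pen16,LRW25}. Very recently Wice \cite{Wic26} showed that a static congestion approximator suffices for a long IPM step, and obtained exact minimum-cost flow in expected time $\tO(m)$.

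Wice's algorithm uses randomness in two places. Its optimizer samples cuts and edges, and the construction of the approximator uses random vectors to find sparse cuts or certify expansion. The second use is a well-known obstacle to derandomization. Deterministic methods for that task, such as \cite{CGL20}, lose a factor of the form $2^{\log^{c}m}$ in time or in quality.

\subsection{Our Contribution}

We show that maximum flow can be solved deterministically in time
\[
m\cdot 2^{O((\log\log m)^2)}\log U=m\,(\log m)^{O(\log\log m)}\log U .
\]
For polynomially bounded data we get time $m\cdot 2^{O((\log\log m)^2)}$ for minimum-cost flow, and hence for weighted bipartite matching (Theorem~\ref{thm:main}). The bound holds at every density. It does not reach the polylogarithmic overhead of the randomized algorithm; Section~\ref{sec:conclusion} identifies the one lemma responsible for the difference.

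The main idea is that we need to route only the errors our own optimizer makes. The optimizer accumulates a flow over time and keeps it nearly conserved on a given list of vertex sets. It does not require the list to be complete, and the list may change while it runs. A data structure, which we call the \emph{router}, routes the accumulated error through a sequence of smaller and smaller graphs whose edges stand for walks in the input graph. When it gets stuck, it has found a sparse cut in one of these graphs. It then either adds many walks across that cut, or finds a sparse cut of the input graph and adds it to the optimizer's list. The total cost of both events is small.

Several ingredients come from earlier work. The plan of taking logarithmically many long steps, each in a fixed norm and with the help of a family of cuts, is Wice's \cite{Wic26}. Measuring the conservation error on cuts goes back to Sherman \cite{She13}, and building the cuts from the bottom up is in the spirit of \cite{LRW25}. Our optimizer uses a look-ahead step of extragradient type \cite{Kor76}, with step sizes that grow with the distance travelled, as in \cite{IHC23}. The router uses local load balancing \cite{AL93}, local flows with level cuts \cite{OZ14,HRW17}, the entropy analysis of the cut-matching game \cite{KRV09,KKOV07}, and the edge ranks of \cite{HLT01}.

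\section{Preliminaries}

We work on a word RAM whose words hold an input number or an index, and we assume that $m$ is large. The notation $\tO(\cdot)$ hides factors $\log^{O(1)}m$, and $\hO(\cdot)$ hides factors $2^{O((\log\log m)^2)}$. We write $a=b\pm c$ for $|a-b|\le c$. Graphs may have parallel edges.

\textbf{Flows and Potentials.} The net outflow of a flow $f$ at $v$ is $\dv f(v)$, and $f$ is a \emph{circulation} if $\dv f=0$. On an undirected edge we have $f_{uv}=-f_{vu}$. For vertex potentials $y$ and an edge $e$ oriented from $u$ to $v$, let $\nabla_e y=y_v-y_u$. Every circulation $f$ satisfies $\sum_e f_e\nabla_e y=0$.

\textbf{Minimum-Cost Flow Problem.} Given integer capacities $u_e\ge1$, costs $c_e$ and demands summing to zero, we want a flow $0\le f\le u$ of least cost whose net inflows equal the demands. It is enough to find a fractional flow whose cost exceeds the optimum by less than $1$, because of the following result.

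\begin{theorem}[\cite{KP15}]\label{thm:round}
Given a fractional flow with integral net inflows, one can deterministically round each entry up or down in $\tO(m)$ time, keeping the net inflows and not increasing the cost.
\end{theorem}

\textbf{Blocking Flows.} A phase of Dinic's algorithm \cite{Din70} augments along shortest residual paths until the residual distance from source to sink increases. With integer capacities of size $O(1)$, a phase takes linear time.

\textbf{Dynamic Connectivity.} We use the following data structure to keep track of components.

\begin{theorem}[\cite{HLT01}]\label{thm:hlt}
The components of an $n$-vertex graph can be maintained deterministically under edge insertions and deletions in amortized time $O(\log^2 n)$. The component of a vertex and its size can be found in time $O(\log n)$, and it can be listed in time $O(\log n)$ per vertex.
\end{theorem}

\section{Warm up: $O(\log m)$ Iteration Algorithm}\label{sec:ipm}

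This section describes the outer loop and states what a step must achieve. The next section computes the steps. All input numbers are at most $U=m^{O(1)}$ in absolute value, and there are no isolated vertices.

\subsection{IPM Setup}

We remove the capacities in the standard way. Replace each arc $e=(a,b)$ by a vertex $v_e$ of demand $u_e$, an arc $(a,v_e)$ of cost $c_e$ and an arc $(b,v_e)$ of cost $0$, and lower the demand of $b$ by $u_e$. Add a root, joined to each original vertex by an arc of cost $mU$ in each direction. If the input is feasible, no optimal flow uses the root. Indeed, its difference from a flow avoiding the root would contain a cycle that saves $2mU$ on root arcs and costs at most $mU$ elsewhere.

Call the new graph $G$, and let $m'=O(m)$ be its number of arcs. Let $x>0$ be a flow in $G$ meeting the demands, and let $y$ be potentials with slacks $s_e=c_e-\nabla_e y$. We call $(x,y)$ \emph{$\mu$-central} if the weights $w_e=x_es_e/\mu$ satisfy
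\begin{equation}\label{eq:central}
w_e\ge1\ \text{ for all }e,\qquad \sum_e w_e\le 4m' .
\end{equation}
By weak duality, the cost of $x$ is then within $4m'\mu$ of optimal.

To start, put $u_e/2$ units on both arcs at $v_e$. Meet the remaining demands with flows between $2mU$ and $4mU$ on the root arcs. Take $\mu=2(mU)^2$, $y(v_e)=-\lceil 4\mu/u_e\rceil$, and $y=0$ elsewhere. Then every $w_e$ lies in $[1,3]$. From now on we write $m$ for $m'$.

A step changes each $x_e$ by about $x_e\xi_e$. We assign to $\xi_e$ the convex cost
\[
\phi_e(\xi)=\tfrac34w_e\xi-\tfrac35\ln(1+\xi)\quad\text{for }\xi\ge-\tfrac34,\qquad \phi_e(\xi)=+\infty\quad\text{otherwise}.
\]
A subgradient at $\xi$ has the form $q=\frac34w_e-\zeta$, where $\zeta(1+\xi)\ge\frac35$, with equality unless $\xi=-\frac34$. Hence $\zeta(1+\xi)\le\frac35+\frac14\zeta$, which gives
\begin{equation}\label{eq:subgrad}
q\xi\ \ge\ \tfrac34(w_e\xi+\zeta)-\tfrac35\ \ge\ \tfrac34|\xi|-2w_e .
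\end{equation}

Let $\eps=1/100$. A circulation $\delta$ and potentials $Y$ form a \emph{step} if there is a finite sequence of vectors $\xi(t),q(t)$, with $q_e(t)\in\partial\phi_e(\xi_e(t))$, whose averages (marked by a bar) satisfy
\begin{equation}\label{eq:step}
\delta_e/x_e=\bar\xi_e\pm\eps,\qquad x_e\nabla_eY=-\bar q_e\pm\eps,\qquad \sum_e\overline{q_e\xi_e}\le\eps m .
\end{equation}

\begin{lemma}\label{lem:step}
If $(x,y)$ is $\mu$-central and $(\delta,Y)$ is a step, then $(x+\delta,\,y-\mu Y)$ is $\mu/2$-central. No flow or slack shrinks by a factor of more than $5$.
\end{lemma}

\begin{proof}
Let $x',s'$ be the new flows and slacks, and put $\rho_e=x'_e/x_e$ and $\sigma_e=x_es'_e/\mu$. By \eqref{eq:step},
\[
\rho_e=1+\bar\xi_e\pm\eps,\qquad \sigma_e=w_e+x_e\nabla_eY=\tfrac14w_e+\bar\zeta_e\pm\eps .
\]
So $\rho_e\ge0.96(1+\bar\xi_e)\ge\frac15$ and $\sigma_e\ge\frac15w_e+\bar\zeta_e$. Jensen's inequality gives $\bar\zeta_e(1+\bar\xi_e)\ge\frac35$, and therefore $\rho_e\sigma_e\ge\frac12$.

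Since $\delta$ is a circulation, $\sum_e(\rho_e-1)(\sigma_e-w_e)=0$. Using \eqref{eq:central}, \eqref{eq:subgrad} and \eqref{eq:step},
\begin{align*}
\sum_e\rho_e\sigma_e=\sum_e\big((\rho_e-1)w_e+\sigma_e\big)
&\le\sum_e(w_e\bar\xi_e+\bar\zeta_e)+(\tfrac14+\eps)4m+\eps m\\
&\le\tfrac43(\tfrac35+\eps)m+1.05m<2m .\qedhere
\end{align*}
\end{proof}

After $O(\log m)$ steps we have $4m\mu<1$, and Theorem~\ref{thm:round} gives an optimal flow. The last sentence of the lemma bounds all $x_e$ and $s_e$ from below by $m^{-O(1)}$ throughout. By \eqref{eq:central} they are also at most $m^{O(1)}$.

\section{Improved $m\cdot2^{O((\log\log m)^2)}$ Time Algorithm}

In this section we compute a step in time $\hO(m)$, which proves our main result.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that solves minimum-cost flow exactly, or reports infeasibility, in time $m\cdot2^{O((\log\log m)^2)}$ on directed graphs with $m$ arcs and integer data of absolute value $m^{O(1)}$. Maximum $s$-$t$ flow with integer capacities at most $U$, where $U\ge2$ is arbitrary, can be solved deterministically in time $m\cdot2^{O((\log\log m)^2)}\log U$.
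\end{theorem}

The second statement follows from the first by capacity scaling. Reveal the capacities one bit at a time and double the current flow each time. At most $m$ more units can then be sent, so the residual capacities can be truncated to $m$.

We first describe what the router does. It works on an undirected graph $H$ and reads a sequence of \emph{pushes}, each of which sends one unit of flow across one edge. It maintains $O(\log m)$ partitions of $V(H)$ into \emph{clusters}. Between pushes, each cluster is in exactly one \emph{epoch}. An epoch follows a single cluster, which may lose vertices but gains none. It has a \emph{size} $\nu\ge1$ that is fixed when it begins. The router reports the beginning and end of each epoch and all changes to the set of edges leaving its cluster.

Call the pushes \emph{$\theta$-balanced} if, at every moment of every epoch, the pushes made so far in that epoch have sent between $-\theta\nu$ and $\theta\nu$ net units into its cluster. Each push is counted with respect to the cluster at the time it is made.

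\begin{lemma}\label{lem:router}
Let $H$ have $\tO(m)$ vertices and maximum degree at most $7$, and let $\theta=\tO(1)$ be a positive integer. There is a deterministic router for which the following hold as long as the pushes are $\theta$-balanced.
\begin{enumerate}[(i)]
\item During an epoch of size $\nu$, at most $8\nu$ different edges ever leave its cluster.
\item The sizes of all epochs sum to $\tO(m)$. Each edge leaves the cluster in only $\hO(1)$ epochs.
\item Any $P$ pushes take time $\hO(m+P)$. Afterwards the router can output, in time $\hO(m)$, an integral circulation that differs from the sum of the pushes by $\hO(1)$ on each edge.
\end{enumerate}
\end{lemma}

The error in (iii) does not depend on $P$. So we can make it negligible by running the optimizer for long enough and averaging. We prove the lemma in Section~\ref{sec:router}.

\subsection{Computing a Step}

\textbf{Removing the weights.} Fix a central point $(x,y)$. An arc has \emph{class} $j$ if $2^j\le x_e<2^{j+1}$. The classes lie in a range $j_0\le j\le j_1$ of length $O(\log m)$. Fix a spanning tree of $G$ that is maximum with respect to class, ignoring directions. Call the two ends of each arc its \emph{ports}.

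For each $j$ in the range, consider each component formed by the arcs of class above $j$, including isolated vertices. It is spanned by a subtree of our tree. List all ports at its vertices in depth-first order of this subtree, and build a balanced binary search tree on the list. Let $\cT_j$ be the set of edges of these search trees, oriented arbitrarily. Let $r_j(v)$ be the root of the search tree that holds the ports at $v$.

Each edge of $\cT_j$ corresponds to a path in the spanning tree, made of arcs of class above $j$. The ports below an arc of the subtree form an interval of the list, so each arc lies on $O(\log m)$ of these paths. For $j=j_1$ the paths are empty.

Let $H_j$ be the graph on the ports whose edges are the arcs of class $j$, the edges of $\cT_j$, and the edges of $\cT_{j-1}$, where $\cT_{j_0-1}=\emptyset$. Let $H$ be the disjoint union of the graphs $H_j$. Its maximum degree is at most $7$.

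Besides the variables $\xi_e$, we introduce a variable $\xi_a$ for each search tree edge $a$. Its cost is $\phi_a(\xi)=\kappa|\xi|$, where $\kappa=1/\log^2m$. The variables define a flow on $H$, which in $H_j$ equals
\[
x_e\xi_e/2^j\ \text{ on an arc }e,\qquad -\xi_a\ \text{ on }a\in\cT_j,\qquad \xi_a/2\ \text{ on }a\in\cT_{j-1}.
\]

\textbf{The constraints.} For each current epoch we ask that this flow have zero net inflow into the cluster. To keep the constraints sparse, we take the sum along a complete binary tree of depth $d$, where $8\nu\le2^d<16\nu$.

Each edge that ever leaves the cluster gets its own leaf. It leaves the cluster for one interval of time. During that interval the value of its leaf is the flow entering the cluster through it. Otherwise a leaf has value $0$. The root has value $0$. The value of any other internal node is a new variable with cost $\phi=0$. Each internal node $\tau$, with children $\tau_1$ and $\tau_2$, contributes the row
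\[
(A\xi)_\tau=\alpha\big(\tfrac12\,\mathrm{value}(\tau_1)+\tfrac12\,\mathrm{value}(\tau_2)-\mathrm{value}(\tau)\big).
\]
Rows of $A$ have $O(1)$ nonzero entries and columns have $O(\log m)$. So we can fix a power of two $\alpha$, with $1/\alpha=O(\log m)$, such that always $\|A\|_2\le1$. By telescoping,
\begin{equation}\label{eq:telescope}
\text{net inflow into the cluster}=\alpha^{-1}\sum_\tau2^{\mathrm{height}(\tau)}(A\xi)_\tau .
\end{equation}
The rows and variables of an epoch are discarded when it ends.

\textbf{The optimizer.} Each row has a multiplier $p_\tau$. From the vector $\omega=(\xi,p)$ we define
\[
\hat p=p+A\xi,\qquad
\hat\xi_i=\arg\min_{z}\ \phi_i(z)+\tfrac12\big(z-\xi_i+(A^\top\hat p)_i\big)^2,\qquad
g=(g^\xi,g^p)=(\xi-\hat\xi,\,-A\hat\xi).
\]
The optimality condition for $\hat\xi$ says that
\begin{equation}\label{eq:prox}
g^\xi=A^\top\hat p+q\qquad\text{with }q_i\in\partial\phi_i(\hat\xi_i).
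\end{equation}

Time runs from $0$ to $T$ in ticks of length $\eta$. Both are powers of two. The horizon $T=\hO(1)\le m$ is chosen below, and $\eta=m^{-O(1)}$ is sufficiently small. We write $\eta$ times a sum over ticks as an integral.

Each coordinate $i$ has a \emph{published} value $\omega_i$, a \emph{running} value $\tilde\omega_i$ and a \emph{rate} $L_i$. It is created with $\omega_i=\tilde\omega_i=0$ and $L_i=1$. A tick consists of the following.
\begin{enumerate}
\item Compute $\hat\xi$ and $g$ from the published values, and subtract $\eta L_ig_i$ from each $\tilde\omega_i$.
\item If $|\tilde\omega_i|\ge L_i$, publish $\omega_i\leftarrow\tilde\omega_i$ and double $L_i$. Otherwise publish if time $1/L_i$ has passed since $i$ was created or last published.
\item For each edge of $H$, compare the net number of pushes across it with the integral of the flow that $\hat\xi$ defines on it. If they differ by at least $1$, make one push to reduce the difference. Afterwards update $A$.
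\end{enumerate}
We analyze this in exact arithmetic and discuss rounding at the end of this subsection.

\begin{lemma}\label{lem:energy}
At all times, with $i$ ranging over all coordinates ever created,
\begin{equation}\label{eq:energy}
\tfrac14\sum_i(L_i-1)+\int\langle q,\hat\xi\rangle\le0 .
\end{equation}
Consequently $\sum_i(L_i-1)\le32mT$ and $\int\big(\frac34\sum_e|\hat\xi_e|+\kappa\sum_a|\hat\xi_a|\big)\le8mT$. Moreover, the integral of any $g_i$ over any time interval is $O(\log m)$ in absolute value.
\end{lemma}

\begin{proof}
We have $\xi=\hat\xi+g^\xi$ and $\hat p-p=A\hat\xi+Ag^\xi$. With \eqref{eq:prox} and $\|A\|_2\le1$, in every tick
\[
\langle g,\omega\rangle=\|g^\xi\|^2+\langle q,\hat\xi\rangle+\langle A\hat\xi+Ag^\xi,A\hat\xi\rangle\ \ge\ \tfrac12\|g\|^2+\langle q,\hat\xi\rangle .
\]
Call $\tilde\omega_i^2/(2L_i)$ the energy of $i$. Between two publications, $\tilde\omega_i=\omega_i-L_i\int g_i$, where the integral covers time at most $1/L_i$. By Cauchy--Schwarz, the energy has changed since the last publication by
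\[
-\omega_i\int g_i+\frac{L_i}2\Big(\int g_i\Big)^2\le\int\big(\tfrac12g_i^2-\omega_ig_i\big).
\]
Summed over all coordinates and all such periods, this is at most $-\int\langle q,\hat\xi\rangle$. Doubling the rate from $L_i$ to $2L_i$ lowers the energy by at least $L_i/4$. Energies start at zero and are nonnegative, so \eqref{eq:energy} follows. The next two bounds follow from \eqref{eq:subgrad} and \eqref{eq:central}.

In particular all rates and published values, and hence $g$ and $\hat\xi$, are bounded by a fixed polynomial in $m$. For small $\eta$, induction on the ticks gives $\eta|g_i|\le\frac12$, $\eta|\hat\xi_i|\le\frac12$ and $|\tilde\omega_i|\le\frac32L_i$. While $L_i$ is constant, $|\int g_i|$ is the change in $\tilde\omega_i$ divided by $L_i$, which is at most $3$. The rate takes $O(\log m)$ values.
\end{proof}

\begin{lemma}\label{lem:compute}
A step can be computed deterministically in time $\hO(m)$.
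\end{lemma}

\begin{proof}
\emph{The pushes are balanced.} By \eqref{eq:telescope} and Lemma~\ref{lem:energy}, the integral of the inflow over any part of an epoch is $O(\alpha^{-1}d2^d\log m)=\tO(\nu)$ in absolute value. On each edge, the pushes always agree with the integral of the flow to within $2$. By (i), this adds at most $32\nu$. So, by induction on the pushes, they are $\theta$-balanced for some $\theta=\tO(1)$ that does not depend on $T$.

\emph{The circulation.} Take the circulation of (iii), multiply its part in $H_j$ by $2^j$, and add these parts. The result is a circulation on the ports. On an arc $e$ of class $j$ it equals $x_e\int\hat\xi_e\pm\hO(2^j)$. On $a\in\cT_j$ with $j<j_1$, the contributions of $H_j$ and $H_{j+1}$ cancel up to $\hO(2^j)$.

Move the flow on each search tree edge to its path in the spanning tree. This gives a circulation in $G$, and it changes an arc of class $j$ by $\sum_{j'<j}\hO(2^{j'})=\hO(2^j)$. Divide by $T$ to obtain $\delta$. Then $\delta_e/x_e$ is within $\hO(1)/T$ of the average of $\hat\xi_e$.

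\emph{The potentials.} For the variable of a summation node $\tau$, equation \eqref{eq:prox} reads $g^\xi_\tau=\alpha(\frac12\hat p_{\mathrm{parent}(\tau)}-\hat p_\tau)$. Apply Lemma~\ref{lem:energy} along the path to the root. For the parent $\tau$ of a leaf and any time interval, we get
\[
\tfrac\alpha2\int\hat p_\tau=\alpha2^{-d}\int\hat p_{\mathrm{root}}\pm\tO(1).
\]
For a vertex $v$ of $H_j$, let $2^jY_j(v)$ be the time average of the sum of $\alpha2^{-d}\hat p_{\mathrm{root}}$ over the clusters containing $v$. Put $Y_{j_1+1}=0$. By (ii), each edge of $H$ occupies $\hO(1)$ leaves. Averaging \eqref{eq:prox} therefore gives, for $e$ of class $j$ and for $a\in\cT_j$,
\[
x_e\nabla_eY_j+\bar q_e=\pm\hO(1)/T,\qquad 2^j\nabla_a(Y_{j+1}-Y_j)+\bar q_a=\pm\hO(1)/T .
\]
Choose $T=\hO(1)$ so that all the errors $\hO(1)/T$ above are at most $\kappa$. Since $|\bar q_a|\le\kappa$, the function $Y_j-Y_{j+1}$ varies by $O(2^{-j}\kappa\log m)$ on each search tree of $\cT_j$. For a vertex $v$ of $G$, define
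\[
Y(v)=\sum_{j'}(Y_{j'}-Y_{j'+1})(r_{j'}(v)).
\]
Let $e$ have class $j$. The terms with $j'<j$ are the same at both ends of $e$. At each end, the remaining terms sum to the value of $Y_j$ at the port of $e$, up to $O(2^{-j}\kappa\log m)$. Hence $x_e\nabla_eY=-\bar q_e\pm O(\kappa\log m)$.

The last condition in \eqref{eq:step} follows from \eqref{eq:energy}, because $q_i\hat\xi_i\ge0$ for every variable that is not an arc. So $(\delta,Y)$ is a step.

\emph{Running time.} The vectors $\hat p$, $\hat\xi$ and $g$ change only when a coordinate is published or an entry of $A$ changes, and then only in $\tO(1)$ places. In between, all running values and integrals are linear in time. A priority queue therefore lets us jump to the next publication or push.

By (ii) there are $\tO(m)$ coordinates and changes to $A$. By Lemma~\ref{lem:energy} there are $O(T\sum_iL_i)=\hO(m)$ publications and $O(mT/\kappa)=\hO(m)$ pushes. We recover the differences $\nabla Y_j$ by reading the integral of $\hat p_{\mathrm{root}}$ whenever an edge takes or gives up a leaf. These determine $Y_j$ up to a constant on each component of $H_j$, and the argument above holds for any choice of the constants.

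\emph{Rounding.} In the implementation we round $g$ and $\hat\xi$ to multiples of $\eta$ before accumulating them. All quantities are bounded by a polynomial in $m$ that does not depend on $\eta$. So for small enough $\eta=m^{-O(1)}$, rounding adds at most $1$ to the right side of \eqref{eq:energy} and to each integral estimated above, which affects none of the conclusions. The entries of $\delta$ and $Y$ are then dyadic numbers with $O(\log m)$ bits.
\end{proof}

Lemmas~\ref{lem:step} and~\ref{lem:compute} give Theorem~\ref{thm:main}. It remains to build the router.

\subsection{The Router}\label{sec:router}

We treat each component of $H$ separately. Number its vertices in depth-first order, append new vertices until their number $N\ge2$ is a power of two, and join consecutive vertices by new \emph{path edges}. A circulation in this graph vanishes on the appended part. It can be mapped back through the depth-first tree, where each tree edge serves at most two path edges. So from now on $H$ has vertices $1,\dots,N$, contains this path, and has maximum degree at most $\Delta=9$. Fix an integer $\Lambda=\Theta(\log m)$ with $\Lambda\ge\log_2N+1$.

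\textbf{Skeletons.} A \emph{skeleton of scale $B$} is a graph whose \emph{nodes} are dyadic intervals of vertices, together with a set of \emph{deleted} edges of $H$. The first vertex of a node is its \emph{anchor}. Each edge of the skeleton comes with a walk in $H$ that joins the two anchors and avoids deleted edges.

At the start, the nodes are the intervals of length $B$ and there are no edges. A \emph{leaf} is a node without children. There are two basic operations.
\begin{itemize}
\item To \emph{split} a leaf, add its two halves as children. Join them to it by \emph{tree edges}, whose walks follow the path.
\item To \emph{delete} an edge $e$ of $H$, first split leaves until both ends of $e$ are singleton leaves. If $e$ is a path edge, remove the nodes that contain both its ends. Then remove the skeleton edges that lost an end or whose walks use $e$.
\end{itemize}
The leaves always partition the vertices, and every other node has both its children. For a vertex set $S$, let $\partial S$ be the set of undeleted edges leaving $S$. The next lemma says that a sparse cut of a skeleton can be either repaired or turned into a sparse cut of $H$.

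\begin{lemma}\label{lem:skeleton}
There are positive integers $C=\hO(1)$ and $D,\lambda=\tO(1)$ with the following property. Let $B$ be a power of two with $2\le B\le N$, and let $k=8N/B$. A skeleton of scale $B$ can be maintained deterministically under at most $k/C$ deletions, at most $k/16$ splits, and any number of requests.

A \emph{request} consists of a node set $Z$ and a real number $0<F\le|Z|$ such that at most $F/4$ skeleton edges leave $Z$. Let $S$ be the union of the leaves in $Z$. The structure either adds at least $F$ edges to the skeleton, or returns $\partial S'$ for a set $S'$ such that $|\partial S'|\le\lambda F$ and $S'$ differs from $S$ only inside at most $\lambda F$ leaves.

The structure may also split leaves on its own. Over the whole run it creates at most $k$ nodes, each node receives at most $2D$ edges, and the walks use each edge of $H$ at most $C$ times. The total time is $\hO(N+B\sum|Z|)$, where the sum is over the requests.
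\end{lemma}

The proof is in Appendix~\ref{app}. We now use this lemma to prove Lemma~\ref{lem:router}.

\textbf{Levels and epochs.} For $1\le i\le\log_2N$, level $i$ has a skeleton of scale $2^i$. At level $0$ the nodes are the vertices and all edges are deleted. Write $k_i=8N/2^i$. An edge deleted at one level is also deleted at all lower levels. The clusters of a level are the components of its undeleted edges, maintained by Theorem~\ref{thm:hlt}. Each node and each skeleton edge lies inside one cluster, and lower levels refine higher ones.

When a cluster falls into two parts, the part with more vertices keeps the epoch, with ties broken arbitrarily. The nodes of the other part leave it and join a new cluster. A node also joins a cluster when it is created, and leaves when it is removed.

The size $\nu$ of an epoch is the number of nodes in its cluster when it begins. The epoch \emph{expires} once there have been more than $\nu/20$ such arrivals and departures. A new cluster counts as having an expired epoch of size $0$. At level $0$, each vertex has a single epoch, of size $1$.

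We use the following parameters. Each of them and its reciprocal is $\hO(1)$.
\begin{gather*}
\beta=\frac1{64\lambda\Lambda C},\qquad\gamma=\frac{\beta}{32D},\qquad h=40\theta+\frac{4D\Lambda}{\gamma},\qquad\Gamma=336\,\Delta\Lambda C,\\
I=65\Lambda(\Gamma+2)(h+1),\qquad\chi=I/\gamma,\qquad W=8\Delta C(42\Lambda+2D)(3D\chi)^2 .
\end{gather*}

\textbf{Tokens.} Each node $v$ has an integer \emph{load} $\ell_v$, and each skeleton edge has an integer flow $f\in[-\chi,\chi]$. Both start at $0$. A push from $u$ to $v$ places a positive token at $v$ and a negative token at $u$, on level $0$.

A positive token at a node $u$ moves as follows. While there is an edge $uv$ with $\ell_v<\ell_u$ and $f_{uv}<\chi$, it increases $f_{uv}$ by $1$ and moves to $v$. When it cannot move, it increases the load of its node by $1$. It is then \emph{passed up} to the leaf of the next level that contains the anchor of this node, and continues there. A token passed up from the top level stops. Negative tokens behave in the same way with the signs of $\ell$ and $f$ reversed. Note that each token entering a level produces exactly one token at the next level.

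Let $b_v$ be the signed number of tokens that $v$ has received from below, minus the signed number it has passed up. The \emph{offset} of $v$ is $z_v=\dv f(v)-b_v$. Moving tokens does not change offsets. They arise when we forget part of $f$, for example because an edge is removed.

\textbf{Rules.} At the start and after each push, we apply the following rules until none applies. We always take the highest level $i\ge1$ at which some rule applies, and the first rule that applies there. To \emph{isolate} a node means to delete all edges of $H$ at its anchor. This removes the node or leaves it alone in a cluster with one vertex.
\begin{enumerate}
\item If a leaf contains the anchors of more than $32\Lambda$ nodes ever created at level $i-1$, split it.
\item If a node that still has an edge has taken part in Rule 4 a total of $W$ times, isolate it.
\item Suppose an epoch has expired. If its cluster has more than one vertex and contains a node that has seen $\Gamma$ epochs begin, isolate that node. Otherwise begin a new epoch, and reset all loads and flows $f$ in the cluster to $0$.
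\item If $f_{uv}>0$ and $z_u\ge z_v+2$, decrease $f_{uv}$ by $1$.
\item If $\ell_u\ge\ell_v+2$ and $f_{uv}<\chi$, increase $f_{uv}$ by $1$. Start a negative token at $u$ and then a positive token at $v$, and follow both through all higher levels.
\item If $|\ell_v|>h$ for some $v$, take the set $Z$ of Lemma~\ref{lem:sparse} below and make the request $(Z,\beta|Z|)$. If it returns $\partial S'$, delete these edges.
\end{enumerate}
Rule 5 does not change offsets either. Rule 4 moves one unit of offset from $u$ to $v$.

\begin{lemma}\label{lem:bounds}
We always have $|\ell_v|\le h+1$ and $|b_v|\le I$. When Rule 4 does not apply at a level, all its nodes have $|\dv f(v)|\le4I$.
\end{lemma}

\begin{proof}
At level $0$ the loads are at most $\theta$ in absolute value. A higher level receives tokens only when none of its rules applies, so that $|\ell|\le h$, and it then receives one token of each sign. In Rule 5 the negative token lowers a load that is at least $\ell_u$, and the positive token raises a load that is at most $\ell_v$. Neither extends the range of the loads. So $|\ell_v|\le h+1$.

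By Rule 3, the load of a node is reset at most $\Gamma+1$ times. Hence the signed number of tokens it has passed up is always at most $M=(\Gamma+2)(h+1)$ in absolute value. A node $v$ receives tokens only during the interval of time in which it is a leaf. By Rule 1 they come from at most $32\Lambda$ nodes, and each of these contributes at most $2M$ in absolute value. So $|b_v|\le65\Lambda M=I$.

Suppose Rule 4 does not apply, and let $V_t=\{v:z_v\ge t\}$. Flow leaves $V_t$ only towards $V_{t-1}\setminus V_t$. So for $t\ge2I$,
\[
I|V_t|\le\sum_{v\in V_t}\dv f(v)\le2D\chi\,|V_{t-1}\setminus V_t| .
\]
That is, $|V_{t-1}|\ge(1+\gamma/(2D))|V_t|$. There are fewer than $2N$ nodes, so $\max z_v\le2I+4D\Lambda/\gamma\le3I$. The lower bound is symmetric.
\end{proof}

\begin{lemma}\label{lem:sparse}
When Rule 6 is reached, we can find in time $\hO(|Z|)$ a nonempty set $Z$ of nodes in one cluster such that at most $\beta|Z|/4$ skeleton edges leave $Z$, and $Z$ contains at most three quarters of the nodes of that cluster.
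\end{lemma}

\begin{proof}
By symmetry assume $\ell_v=h+1$. Let $Z_t$ be the component of $v$ among the nodes of load at least $t$. Take the largest $t\le h+1$ with $|Z_{t-1}|\le(1+\gamma)|Z_t|$, and put $Z=Z_t$. Then $t\ge h+1-2\Lambda/\gamma\ge(h+1)/2$. Searching for these sets in turn takes time $\hO(|Z|)$.

At most $2D\gamma|Z|$ edges lead from $Z$ to $Z_{t-1}\setminus Z$. Every other edge leaving $Z$ ends at load at most $t-2$. Since Rule 5 does not apply, it carries $\chi$ units out of $Z$. By Lemma~\ref{lem:bounds}, there are at most $2D\gamma|Z|+4I|Z|/\chi$ such edges. The total is at most $8D\gamma|Z|=\beta|Z|/4$.

Next consider the sum of the loads in the cluster, which was $0$ when the epoch began. A token never leaves the cluster in which it started. So the pairs created by Rule 5 at this level or below contribute nothing, and the pushes contribute at most $\theta\nu$. The epoch has not expired, so departing nodes have changed the sum by at most $(h+1)\nu/20$, and at least $0.95\nu$ nodes remain. The mean load is therefore at most $(h+1)/10$. All loads are at least $-(h+1)$, so the fraction of nodes with load at least $(h+1)/2$ is at most $1.1/1.5<3/4$.
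\end{proof}

The last paragraph is where the optimizer helps the router. If the pushes are balanced, overload can only be caused by a sparse cut inside a cluster.

\begin{lemma}\label{lem:budget}
At each level $i\ge1$, the rules make at most $k_i/16$ splits and $k_i/C$ deletions. The epoch sizes sum to at most $42\Lambda k_i$. Rules 4 and 5 are applied $\hO(k_i)$ times, and the requests have $\sum|Z|=\hO(k_i)$.
\end{lemma}

\begin{proof}
Consider the run up to and including the first operation, if any, that would exceed the limits of Lemma~\ref{lem:skeleton}. Until then level $i$ creates at most $k_i$ nodes. The following estimates show that no such operation exists.

\emph{Splits.} For each interval length, Rule 1 splits at most $k_{i-1}/(32\Lambda)$ leaves. This is at most $k_i/16$ in total.

\emph{Epochs.} A node changes cluster at most $\log_2N$ times, since the number of vertices in its cluster at least halves each time. So it causes at most $2\Lambda$ arrivals and departures. The size of an epoch is at most $21$ times the number of these since the previous epoch began. Hence the sizes sum to at most $42\Lambda k_i$. Rule 3 therefore deletes at most $42\Lambda k_i\Delta/\Gamma=k_i/(8C)$ edges.

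\emph{Rule 4.} We always have $|z_v|\le2D\chi+I\le3D\chi$. The sum $\sum_vz_v^2$ drops by at least $2$ in each application of Rule 4. A term rises only when its node is reset or loses an edge, which happens at most $(42\Lambda+2D)k_i$ times in all. So Rule 4 is applied at most $\frac12(42\Lambda+2D)(3D\chi)^2k_i$ times. By the choice of $W$, Rule 2 deletes at most $k_i/(8C)$ edges.

\emph{Requests.} The skeleton receives at most $Dk_i$ edges, so the requests that add edges have $\sum|Z|\le Dk_i/\beta$.

Consider a request in a cluster $X$ that returns $\partial S'$, and write $F=\beta|Z|$. Every non-leaf has two children. Counting these children shows that a node set $Z'$ left by at most $F/4$ edges contains at least $(|Z'|-F/4)/2$ leaves. Apply this to $Z$ and to the other nodes of $X$, of which there are at least $|Z|/3$. Since $(\lambda+1)F\le|Z|/32$, both $X\cap S'$ and $X\setminus S'$ contain at least $|Z|/8$ leaves.

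Deleting $\partial S'$ thus at least halves the number of vertices in the cluster of the anchor, for at least $|Z|/8$ nodes. So these requests have $\sum|Z|\le8\Lambda k_i$, and they delete at most $8\lambda\beta\Lambda k_i=k_i/(8C)$ edges. Counting the deletions passed down from higher levels, level $i$ sees at most $\sum_{i'\ge i}3k_{i'}/(8C)<k_i/C$.

\emph{Rule 5.} Consider the sum of $\chi-f_{uv}$ over the edges with $\ell_u\ge\ell_v+2$. Moving a token across an edge does not increase it. Neither does raising a load, because a positive token stops only when all edges to lower loads are saturated. The same holds for negative tokens. Resets and removals do not increase the sum. A new edge adds at most $\chi$, and Rule 4 adds at most $1$. Rule 5 lowers the sum by at least $1$, so it is applied $\hO(k_i)$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:router}]
An edge leaving a cluster is deleted, so its inner end is a singleton node of the cluster. Before an epoch expires, at most $1.05\nu$ nodes ever belong to its cluster. Each vertex has at most $7$ edges other than path edges, which gives (i). A node takes part in at most $\Gamma+2$ epochs, and with Lemma~\ref{lem:budget} this gives (ii).

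There are $\hO(m+P)$ tokens, and each makes $O(h)$ moves per level. When a cluster falls apart we scan the smaller part, and when an epoch begins we scan its nodes. This keeps the node lists and boundary edges up to date. After a change at a node, only its own edges and counters need to be checked for applicable rules. The skeleton at level $i$ costs $\hO(N+2^ik_i)=\hO(N)$. So the total time is $\hO(m+P)$.

To obtain the circulation, add to the pushes all the flow sent by Rule 5 and by the tokens. Here a positive token sends one unit in its direction of travel, and a negative token sends one unit against it. There are three kinds of terms.
\begin{itemize}
\item On a skeleton edge, the net flow sent differs from the last value of $f$ only through Rule 4 and resets. So it is at most $W+(\Gamma+2)\chi$ in absolute value. We send it along the walk of the edge, and these walks have congestion at most $C$ per level.
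\item A token that is passed up travels along the path, inside the receiving node, to its anchor. By the proof of Lemma~\ref{lem:bounds}, each receiving node puts net flow at most $I$ on a path edge. A path edge lies in at most $\Lambda$ nodes per level.
\item The top level has at most $8$ nodes. The signed numbers of tokens they have passed up sum to zero and are at most $I$ each in absolute value. We cancel them along the path.
\end{itemize}
The result is an integral circulation, and we have added $\hO(1)$ to each edge.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that exact maximum flow can be solved deterministically with overhead $(\log m)^{O(\log\log m)}$. The natural goal is deterministic time $m\log^{O(1)}m$, and we have not reached it. The only loss that is not polylogarithmic comes from Lemma~\ref{lem:skeleton}. Its proof uses $O(\log\log m)$ layers of recursion and loses a polylogarithmic factor in each. A version of that lemma with polylogarithmic congestion and overhead would give time $\tO(m)$ with no other change.

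Our clusters need not be expanders, so the method does not give a faster deterministic expander decomposition. It would be interesting to know which other applications of expander decompositions can make do with cuts found on demand.

\appendix
\section{Missing Proofs}\label{app}

We need one auxiliary data structure. It lists the edges of a cut without scanning either side.

\begin{lemma}\label{lem:list}
Consider a multigraph, initially without edges, whose vertices come from a set of size at most $4N$. It undergoes edge insertions and deletions. A query gives a two-coloring of the $n'$ current vertices and a number $s$. It asks for $s$ bichromatic edges, or for all of them if there are fewer. This can be supported deterministically in amortized time $\tO(1)$ per update and $\tO(n'+s)$ per query.
\end{lemma}

\begin{proof}
Ignore loops. Each edge has a rank, which is $0$ on insertion. Let $G_r$ consist of the edges of rank at least $r$. We maintain its components by Theorem~\ref{thm:hlt}. The invariant is that a component of $G_r$ with an edge has at most $4N/2^r$ vertices. So ranks are $O(\log N)$.

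A query handles the ranks from highest to lowest. At rank $r$, take the smaller color class of each component of $G_r$, and scan the edges of rank $r$ at its vertices. Report and remove each bichromatic edge, and raise each other edge to rank $r+1$. This finds all bichromatic edges of rank $r$. All remaining edges of higher rank are monochromatic, so the component of a raised edge in $G_{r+1}$ lies inside the smaller class. Thus the invariant is kept.

We stop after $s$ reports and reinsert the reported edges at rank $0$. Each scanned edge is paid for by a report or by a rise in rank.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
We answer a request by computing a flow in a finer skeleton. When that flow is blocked, we make a request to the finer skeleton. Put
\[
D=128\Delta\Lambda^2,\qquad J^*=\lceil3\log_2\Lambda\rceil+1,\qquad C=(12D\Lambda)^{J^*+1},\qquad\lambda=3\Delta(J^*)^2 .
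\]

\textbf{The chain of skeletons.} Start with the scale $B$. While the current scale exceeds $(4C)^3$, pass to the least power of two that is at least its $2/3$ power. Finally append the scale $1$. Number these scales as $1=B_0<B_1<\dots<B_J=B$.

Each pass multiplies the logarithm of the scale by at most $3/4$, so $J\le J^*$. We have $B_1\le(4C)^3$, and $2C\le B_j/B_{j-1}\le\sqrt{B_{j-1}}$ for $j\ge2$. Within this proof let
\[
k_j=8N/B_j,\qquad K_j=16\Lambda B_j/B_{j-1},\qquad\text{so that}\quad K_j^2=\hO(B_{j-1}).
\]

We keep a skeleton $\cS_j$ of each scale $B_j$, and the user sees $\cS_J$. Write $\partial_j$ for boundaries with respect to the edges undeleted in $\cS_j$. Besides tree edges, a skeleton has \emph{direct edges} and \emph{links}. A direct edge is a copy of an edge of $H$ between two singleton leaves. In $\cS_0$ all undeleted edges of $H$ are direct edges. We maintain three properties for $j\ge1$.
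\begin{enumerate}[(a)]
\item Each leaf of $\cS_{j-1}$ lies in a leaf of $\cS_j$. To keep this, when we split a leaf of $\cS_j$ that is also a leaf of $\cS_{j-1}$, we split it there too.
\item An edge deleted in $\cS_j$ is also deleted in $\cS_{j-1}$. An edge deleted in $\cS_{j-1}$ but not in $\cS_j$ is a direct edge of $\cS_j$.
\item A node receives at most $D$ links. Links are attached only to leaves, and a leaf that has received $D$ links is \emph{full}. We split a full leaf at once, unless it is a singleton $\{v\}$. In that case we take each edge $vv'$ that is undeleted in $\cS_{j-1}$. We split until $\{v'\}$ is a leaf of $\cS_j$, add $vv'$ as a direct edge, and delete it in $\cS_{j-1},\dots,\cS_0$. Afterwards $v$ has no edges in $\cS_{j-1}$, so the procedure below gives it no more links.
\end{enumerate}
Thus a node receives at most $D+\Delta+3\le2D$ edges.

\textbf{The procedure.} A call $\textsc{Cross}_j(S,F)$ requires that $S$ be the union of the leaves in a node set $Z$ of $\cS_j$ that is left by at most $F/4$ edges. It is given a membership test for $S$, and a list of $\min\{|\partial_jS|,s_j\}$ edges of $\partial_jS$, where $s_j=3\Delta B_j\cF$. For a request by the user we prepare these by scanning $S$, in time $\tO(B|Z|)$.

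The call either \emph{succeeds} or returns a set. To succeed is to add a \emph{batch} of $\cF$ links, each from a leaf inside $S$ to a leaf outside, with all $2\cF$ end leaves distinct. For $j=0$ the call returns $S$, and $|\partial_0S|\le F/4$. For $j\ge1$ there are two cases.

\emph{Case 1: the list has $s_j$ edges.} By (b), at most $F/4$ of them are deleted in $\cS_{j-1}$. A leaf meets at most $\Delta B_j$ edges of $H$. So among the others we can greedily choose $\cF$ edges whose ends lie in distinct leaves. Extend each along the path to the two anchors. These are the links, and the call succeeds.

\emph{Case 2: the list is shorter,} so it is all of $\partial_jS$. We make one or more \emph{attempts}. An attempt begins by splitting leaves of $\cS_j$ until each contains the anchors of at most $K_j$ nodes ever created in $\cS_{j-1}$. It then works in the following network, starting from the zero flow.

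The vertices are a source, a sink, the leaves of $\cS_j$ and the nodes of $\cS_{j-1}$. For a leaf $P\subseteq S$, there are unit arcs from the source to $P$ and from $P$ to each node anchored in $P$. For any other leaf $P$, there are unit arcs to $P$ from each node anchored in it, and from $P$ to the sink. Each edge of $\cS_{j-1}$ has capacity $8$ in both directions. A leaf of $\cS_j$ is \emph{used} if it carries flow. Augmenting never makes a used leaf unused. The attempt repeats the following \emph{round}.
\begin{enumerate}
\item Run Dinic's algorithm until the flow has value $\cF$ or the residual distance from source to sink is at least $68DK_j+6$.
\item If the value is $\cF$, decompose the flow into paths. Turn each path into a link by concatenating the walks of its edges and extending to the anchors of its end leaves. The call succeeds.
\item Otherwise take the node set $Z'$ described next, and let $S'$ be the union of its leaves. Call $\textsc{Cross}_{j-1}(S',F)$. If this returns a set, return the same set.
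\item If at least $K_j\cF$ nodes have been created in $\cS_{j-1}$ since the first round of this attempt began, start a new attempt. Otherwise keep the flow for the next round.
\end{enumerate}
The inner call does not change $\cS_j$, and it deletes and removes nothing in $\cS_{j-1}$. So the flow stays valid.

\textbf{The cut in step 3.} The flow has value less than $F$, so fewer than $2F$ leaves are used. If any leaf is used then $F>1$. In either case, at most $4FK_j$ nodes are anchored in used leaves. The total residual capacity among these nodes and leaves is at most $(16D+1)\cdot4FK_j\le68DK_jF$.

Sort the network into layers by residual distance from the source. Unused leaves inside $S$, and the nodes anchored in them, lie in layers $1$ and $2$. Unused leaves outside $S$, and the nodes anchored in them, are within distance $2$ of the sink. So layers $3$ to $68DK_j+3$ contain only used leaves and their nodes.

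Hence for some $r$ with $3\le r\le68DK_j+2$, the residual capacity from layer $r$ to layer $r+1$ is at most $F$. The cut after layer $r$ has capacity less than $2F$. Let $Z'$ be the set of nodes of $\cS_{j-1}$ on its source side. At most $F/4$ edges of $\cS_{j-1}$ leave $Z'$, as the inner call requires. By (a), $S'$ agrees with $S$ outside the used leaves.

\textbf{The returned set.} By induction and (a), a set $S''$ returned by $\textsc{Cross}_j(S,F)$ differs from $S$ only inside at most $2jF$ leaves of $\cS_j$.

By (b), an edge of $\partial_jS''\setminus\partial_{j-1}S''$ is a direct edge of $\cS_j$. It either leaves $Z$, or it meets a singleton leaf on which $S''$ and $S$ differ. There are at most $F/4+2j\Delta F$ such edges, and we find them by testing $\partial_jS$ and the edges at those leaves. Summing over the chain gives $|\partial_JS''|\le3\Delta J^2F\le\lambda F$.

\textbf{Congestion.} Let $C_j$ be the largest number of times that the walks ever created in $\cS_j$ use one edge of $H$. Then $C_0=1$.

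A vertex lies in at most $\Lambda$ leaves of $\cS_j$ over time. So it lies in an end leaf of at most $D\Lambda$ batches. On a shortest augmenting path, only the first and last nodes can be anchored in unused leaves, and those leaves then become used. Hence all nodes that carry flow are anchored in used leaves. When the call succeeds, these are exactly the end leaves of the batch.

A batch uses each edge of $\cS_{j-1}$ at most $8$ times. Apart from those walks, it uses an edge of $H$ at most once, and only if the edge meets an end leaf. Tree edges and direct edges add at most $\Lambda+1$. So
\[
C_j\le D\Lambda(8C_{j-1}+1)+\Lambda+1,\qquad\text{and hence}\qquad C_j\le(12D\Lambda)^j .
\]
In particular, one deletion removes at most $C_j+D\Lambda\le C$ links from $\cS_j$.

\textbf{Counting links.} Suppose that so far $\cS_j$ has had at most $k_j$ nodes and $k_j/C$ deletions. Then at most $k_j$ of its links have been removed. We claim that it has received at most $4\Lambda k_j$ links.

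Give each node ever created a probability distribution $\pi_v$ on these nodes, initially concentrated on $v$. Replay the batches in order, using only the links that have not been removed. For each such link $uv$, replace $\pi_u$ and $\pi_v$ by their average.

Fix a batch and its set $Z$. Nodes created during the call are put on the side of their parents, and nodes absent at that time are put outside $Z$. Let $a_v$ be the mass that $\pi_v$ gives to the side not containing $v$. The sum $\sum_va_v$ changes only when we average across the cut, and then it grows by at most $1$. All earlier links of the replay were present when the call was made, so $\sum_va_v\le F/4$ just before the batch.

By Pinsker's inequality, a link $uv$ of the batch raises the total entropy, in nats, by at least
\[
\tfrac14\|\pi_u-\pi_v\|_1^2\ge(1-a_u-a_v)^2\ge1-2a_u-2a_v .
\]
The ends of these links are distinct. So the batch gains at least its number of surviving links minus $F/2$. The total entropy never exceeds $k_j\Lambda$. Summing over batches gives $\frac12\sum\cF-k_j\le k_j\Lambda$, which proves the claim.

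\textbf{Counting nodes and deletions.} We show that each $\cS_j$ with $j\ge1$ has at most $k_j$ nodes and $k_j/C$ deletions. The skeleton $\cS_0$ has $N\le k_0$ nodes. Suppose the bounds hold before some operation. We count all operations up to and including that one.

By the claim, at most $8\Lambda k_j/D=k_j/(16\Delta\Lambda)$ leaves of $\cS_j$ have become full. Splits in $\cS_j$ have four causes.
\begin{itemize}
\item A full leaf causes at most $\Delta\Lambda$ splits, for a total of at most $k_j/16$.
\item Deletions cause at most $2\Lambda k_j/C\le k_j/16$ splits.
\item The beginnings of attempts cause at most $k_{j-1}/K_j$ splits for each interval length, for a total of at most $k_j/16$.
\item Property (a) causes at most $k_{j+1}\le k_j/16$ splits if $j<J$. The user causes at most $k_J/16$ if $j=J$.
\end{itemize}
There are $k_j/8$ initial nodes, so there are at most $5k_j/8$ nodes in all. For $j\ge2$, the number of deletions in $\cS_{j-1}$ is at most
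\[
k_j/C+k_j/(16\Lambda)\le k_j\le k_{j-1}/C .
\]
For $\cS_J$ the bound on deletions is assumed. So no operation can be the first to break a bound.

\textbf{Running time.} Walks are stored explicitly, and each edge of $H$ lists the walks that use it. All changes to the skeletons therefore cost $\hO(N)$ in total. Case 1 takes time $\hO(B_j\cF)$.

In Case 2 we never build the whole network. Call an edge of $\cS_{j-1}$ \emph{crossing} if exactly one of its anchors lies in $S$. Its walk uses an edge of $\partial_jS$, so at the start of an attempt we can list the crossing edges in time $\hO(B_j\cF)$. Edges created later are examined when they appear.

Each round first augments along crossing edges between two unused leaves, and each edge is tried only once per attempt. After that, every edge of $\cS_{j-1}$ on a shortest augmenting path has an end anchored in a used leaf. So a phase of Dinic's algorithm takes time $\hO(K_j\cF)$, and step 1 takes time $\hO(K_j^2\cF)=\hO(B_{j-1}\cF)$.

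The membership test for $S'$ stores the leaves of $\cS_{j-1}$ that lie in used leaves, and refers other vertices to the test for $S$. To list edges of $\partial_{j-1}S'$, each attempt keeps one instance of Lemma~\ref{lem:list}. Its vertices are the leaves of $\cS_{j-1}$ inside used leaves, one vertex for the rest of $S$, and one for the rest of the complement. Its edges are the edges undeleted in $\cS_{j-1}$ that meet a used leaf or lie in $\partial_jS$.

There are $O(B_j\cF)$ such edges. Each is reinserted $O(\Lambda)$ times as leaves become used or are split. A query takes amortized time $\hO((K_j+B_{j-1})\cF)$. Altogether, an attempt costs $\hO(B_j\cF)$, plus $\hO(B_{j-1}\cF)$ for each round.

It remains to add up these costs. The successful calls on $\cS_j$ have $\sum\cF\le4\Lambda k_j$. The abandoned attempts have $\sum\cF\le k_{j-1}/K_j\le k_j$. Every round either ends its call or contains a successful call on $\cS_{j-1}$ with the same $F$. So these cost $\hO(k_jB_j+k_{j-1}B_{j-1})=\hO(N)$. An unsuccessful call ends all the calls enclosing it. Hence each request by the user causes at most $J+1$ unsuccessful calls, which add $\hO(B|Z|)$ to the time.
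\end{proof}

\end{document}
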